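# THE GROWTH OF HEEGAARD GENUS IN ABELIAN COVERS IS UNDECIDABLE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The Heegaard genus $g(M)$ of a hyperbolic 3-manifold $M$ is computable. This was proved by Lackenby [10] when $M$ has boundary, and by Li [11] when $M$ is closed. Often, however, one needs to know how the genus behaves throughout a family of finite covers. We show that no algorithm can determine this, even for very simple families.

Let $M$ be closed and orientable, and let $\phi\colon \pi_1(M)\to\mathbb Z^2$ be a surjective homomorphism. Let $M_n$ be the cover of degree $n^2$ corresponding to $\phi^{-1}(n\mathbb Z^2)$. Heegaard surfaces lift to Heegaard surfaces, and so
$$g(M_n)-1\le n^2\,(g(M)-1).$$
Equality holds exactly when a minimal genus Heegaard surface for $M$ lifts to one for $M_n$.

**Theorem 1.1.** *There is no algorithm that takes a closed orientable hyperbolic 3-manifold $M$ and a surjection $\phi\colon\pi_1(M)\to\mathbb Z^2$, and decides whether $g(M_n)-1=n^2(g(M)-1)$ for all $n$. This remains true when $M$ ranges only over the finite covers of a certain fixed hyperbolic 3-manifold.*

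Here, $M$ is given by a triangulation and $\phi$ by a simplicial cocycle. Following [9], the *Heegaard gradient* of $(M,\phi)$ is
$$\inf_n\ \frac{2g(M_n)-2}{n^2}.$$

**Corollary 1.2.** *There is no algorithm to decide whether the Heegaard gradient of $(M,\phi)$ equals a given integer. Moreover, when a minimal genus Heegaard surface fails to remain minimal in some $M_n$, the least such $n$ admits no computable upper bound in terms of $(M,\phi)$.*

The corresponding limit for first Betti numbers is a computable integer, the rank of the Alexander module. The Heegaard gradient need not even be algebraic.

**Theorem 1.3.** *There is a closed orientable hyperbolic 3-manifold $M$, with a surjection $\phi\colon\pi_1(M)\to\mathbb Z^2$, whose Heegaard gradient is transcendental.*

These results rest on an exact formula for the genus of a large class of covers of one manifold. Graphs may have loops and multiple edges. The *frustration* $f(\Gamma)$ of a finite graph $\Gamma$ is the minimum, over all assignments of signs to its vertices, of the number of edges whose endpoints have the same sign. In other words, it is the number of edges minus the size of a maximum cut.

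**Theorem 1.4.** *Let $B$ be a bouquet of $k\ge1$ circles. There is a closed orientable hyperbolic 3-manifold $M_B$, and a $\pi_1$-surjective map $M_B\to B$, with the following property. If $\Gamma\to B$ is any connected cover with finite degree $d$, then the induced cover $M_\Gamma\to M_B$ satisfies*
$$g(M_\Gamma)=1+(4k^2+2k)\,d+2f(\Gamma).$$

It follows from this that the ground state energy of any integer-valued, finite-range spin system on $\mathbb Z^2$ can be read off from the Heegaard genera of abelian covers (Theorem 5.1).

The homomorphism $\phi$ is an essential part of these statements. If all finite covers are allowed, then the genus of a closed hyperbolic 3-manifold always fails to be multiplicative, by Agol's virtual fibring theorem [1]. We make no claim about towers of subgroups with trivial intersection. For homomorphisms onto $\mathbb Z$, the vanishing of the Heegaard gradient was characterised by DeBlois, Friedl and Vidussi [4].

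The closest earlier work is the proof by Bachman, Derby-Talbot and Sedgwick [2] that computing Heegaard genus is NP-hard. From them we take the idea of gluing many pieces together, so that the direction in which a Heegaard splitting passes through a piece records a Boolean variable. Their gluings are chosen to be complicated in terms of the genus of the whole manifold. This is not possible in an infinite family of covers, where the pieces stay fixed and the genus tends to infinity. The theorems of Kobayashi and Qiu [7] and Yang and Lei [21], on amalgamating two high distance splittings, have the same limitation.

We get around this by dividing the genus of a generalised Heegaard splitting among the pieces. Each share is bounded below by a constant. Wherever the splitting fails to respect the gluing surfaces, some nearby share is large enough to pay for all the neighbouring pieces. Thus, the distance that we require is independent of the number of pieces.

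The ingredients have the following origins. Section 2 constructs the manifolds, and recalls theorems of Scharlemann and Tomova. The arguments in Section 3 are variants of known ones (see [3] and [7]). Section 4 contains the local count, which is the main new step, although Euler characteristic counts in compression bodies have been used before, for instance by Schultens [17]. Section 5 assembles standard reductions from [5] and [13]; compare also [8]. Section 6 proves the first three results above. Exact minimisation of energy per site is known to be undecidable [19], but we need a more specific statement and so we prove it directly. Theorem 1.3 additionally relies on a theorem of Watson and Cubitt [20].

## 2. Manifolds modelled on graphs

All 3-manifolds and surfaces are compact and orientable. A connected properly embedded surface, other than a sphere or disc, is *essential* if it is incompressible and not boundary parallel. We use two standard facts about connected incompressible surfaces. Such a surface in a product region, with any boundary lying in one end, is parallel into that end [18]. Such a surface in a compression body $C$, if it is disjoint from $\partial_+C$, is parallel into $\partial_-C$ [14].

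The *distance* of a Heegaard surface is the least distance, in its curve complex, between two curves bounding compression discs on opposite sides. A *boundary stabilisation* tubes a Heegaard surface to a parallel copy of a boundary component along a vertical arc. It moves that component to the other side, and increases the genus by the genus of that component.

**Theorem 2.1.** *Let $\Sigma$ be a Heegaard surface for $X$ with distance at least $D\geq 3$. Then $X$ is irreducible and has incompressible boundary. Furthermore:*

*(i) every essential surface $R$ in $X$ satisfies $-\chi(R)\ge D-2$;*

*(ii) every Heegaard surface $S$ for $X$ with $2g(S)<D$ is obtained from $\Sigma$ by isotopy, stabilisations and boundary stabilisations.*

The first assertion and (i) are contained in Theorem 3.1 of Scharlemann [14], which extends a theorem of Hartshorn. Part (ii) is the main theorem of Scharlemann and Tomova [16].

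Fix $k\ge 1$, and set
$$h=4k+1,\qquad D=120k^2.$$
By Hempel [6], there is a closed 3-manifold with a genus $h$ Heegaard splitting $H_1\cup_\Sigma H_2$ of distance at least $D$. View each $H_i$ as a boundary connected sum of a solid torus and $2k$ genus two handlebodies. We define two manifolds by removing open regular neighbourhoods of spines of some of these genus two summands.

- For $P$, remove all $2k$ spines in $H_1$.
- For $Q$, remove one spine in $H_1$ and one in $H_2$.

Then $\Sigma$ is a Heegaard surface for both $P$ and $Q$. It still has distance at least $D$, because its compression discs are compression discs in $H_1$ and $H_2$. The $2k$ boundary components of $P$ lie on the same side of $\Sigma$. The two boundary components of $Q$ lie on opposite sides.

Group the components of $\partial P$ into $k$ pairs. Join each pair by a copy of $Q$, using any orientation-reversing gluing maps. The result is $M_B$. It maps to $B$, with $P$ going to the vertex and each copy of $Q$ going over a circle.

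If $\Gamma\to B$ has degree $d$, then $M_\Gamma$ consists of $d$ copies of $P$, one for each vertex, and $kd$ copies of $Q$, one for each edge. We call these the *pieces*. We colour the copies of $P$ black and the copies of $Q$ white. Let $F$ be the union of their boundaries. Each component of $F$ has genus two, and has a black piece on one side and a white piece on the other.

By Theorem 2.1, the pieces are irreducible, have incompressible boundary, and contain no essential annuli or tori. In particular, they are not products. Hence, $F$ is incompressible, and $M_\Gamma$ is irreducible and atoroidal. So $M_\Gamma$ is hyperbolic, by Thurston's theorem [12].

We use the following form of a *generalised Heegaard splitting* of a connected 3-manifold $X$. A closed surface $T$ in the interior of $X$ cuts it into connected *blocks* $N_1,\dots,N_r$. Each block has a Heegaard splitting $N_j=V_j\cup_{S_j}W_j$. Each component of $T$ lies in $\partial_-W_i\cap\partial_-V_j$ for some $i<j$. Inserting product regions converts this into the form used in Section 3 of [10].

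Amalgamation produces a Heegaard splitting $V\cup_SW$ of $X$, in which $\partial_-V$ consists of the components of $\partial X$ lying in the $\partial_-V_j$. For a compression body $C$, set $\delta(C)=\chi(\partial_-C)-\chi(\partial_+C)$. The sum of these quantities is preserved by amalgamation, and so
$$\sum_j\big(\delta(V_j)+\delta(W_j)\big)=\chi(\partial X)-2\chi(S).\tag{1}$$
When $X$ is closed, this equals $4(g(S)-1)$.

For a piece $X$, let $c_0(X)=\chi(\partial X)-2\chi(\Sigma)$. Thus $c_0(P)=12k$ and $c_0(Q)=16k-4$. The sum over all pieces of $M_\Gamma$ is $(16k^2+8k)d$. So Theorem 1.4 asserts that
$$4\,(g(M_\Gamma)-1)=\sum_Xc_0(X)+8f(\Gamma).\tag{2}$$

**Proposition 2.2.** *The left-hand side of (2) is at most the right-hand side.*

*Proof.* Assign signs to the vertices of $\Gamma$ so as to realise $f(\Gamma)$. Each piece will be a block, with Heegaard surface $\Sigma$. In a positive black piece, take $V_j$ to be the handlebody. In a negative one, take $W_j$ to be the handlebody.

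If an edge has endpoints of opposite signs, let $V_j$ be the side of its white piece that meets the positive black piece. If the signs agree, label the two sides of the white piece arbitrarily. Then exactly one of its two boundary components has either a $V$ on both sides or a $W$ on both sides.

Thicken each such component to a new block. Give this block the genus four Heegaard surface formed by tubing together copies of its two boundary components along a vertical arc. One side of this surface is a handlebody. Call the handlebody $V_j$ in the first case and $W_j$ in the second.

Now order the blocks. First come those in which $V_j$ is a handlebody, then the white pieces, and then those in which $W_j$ is a handlebody. This is a generalised Heegaard splitting. Each piece contributes $c_0(X)$ to (1), and each of the $f(\Gamma)$ new blocks contributes $-4+12=8$. $\square$

## 3. Positioning a generalised Heegaard splitting

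We now start on the reverse inequality. A minimal genus Heegaard splitting of $M_\Gamma$ is irreducible. By Scharlemann and Thompson [15] (see also Theorem 3.4 of [10]), it is the amalgamation of a generalised Heegaard splitting in which $T$ is incompressible and has no sphere components, and each $S_j$ is strongly irreducible.

We delete any block in which both $V_j$ and $W_j$ are products. It is impossible for just one of them to be a product, since $T$ is incompressible. So each $S_j$ compresses to both sides. The blocks are irreducible. We fix this generalised splitting throughout this section and the next.

Isotope it so that each component of $F$ is either a component of $T$ or is transverse to $T$. Call a component of the first kind *thin*, and let $F'$ be the union of the remaining components of $F$. Choose the position to maximise the number of thin components and, subject to this, to minimise the number of curves of $T\cap F'$.

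**Lemma 3.1.** *In this position:*

*(i) each curve of $T\cap F'$ is essential in both surfaces;*

*(ii) no component of $F'\cap N_j$ is boundary parallel in $N_j$;*

*(iii) for each piece $X$, every component of $T\cap X$ with non-empty boundary is essential in $X$.*

*Proof.* Part (i) is the usual innermost disc argument. The balls that it uses cannot contain a thin component. So the components in (ii) and (iii) are incompressible.

Suppose that (ii) or (iii) fails. Passing to an innermost boundary parallel component, we obtain a product region $Z$ between some $R\subset T$ and $R'\subset F'$, with interior disjoint from $T\cup F$.

If $R$ has boundary, then pushing it across $Z$ reduces the number of curves. If $R$ is closed, then it is not a component of $F$, because no piece is a product. So we may isotope it onto $R'$, increasing the number of thin components. Both are contradictions. $\square$

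**Lemma 3.2.** *Each $S_j$ may be isotoped within $N_j$ so that every curve of $S_j\cap F'$ is essential in both surfaces, and so that the following holds for at least one of the two colours. If $X$ is a piece of that colour, then every component of $S_j\cap X$ with non-empty boundary is essential in $X$.*

*Proof.* Let $\Phi=F'\cap N_j$. Take a sweepout of $N_j$ by copies $S^t$ of $S_j$, where $0<t<1$, running from a spine of $V_j$ to a spine of $W_j$. We may assume that $S^t$ is transverse to $\Phi$, apart from at finitely many values of $t$, at each of which there is a single centre or saddle tangency.

At a regular value $t$, a *meridian* is an essential curve in $S^t$ that is disjoint from $\Phi$ and bounds a disc on one side of $S^t$ in $N_j$. The disc may intersect $\Phi$. Each meridian is either black or white.

Suppose that there are meridians of both colours at every regular value. Meridians of different colours are disjoint. So, by strong irreducibility, all the meridians at a given level bound discs on just one side, which is the same for all of them. This is the $V_j$ side when $t$ is near $0$, and the $W_j$ side when $t$ is near $1$.

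However, as $t$ passes a tangency, the part of $S^t$ of one colour gains a disc or a band, and is otherwise unchanged. A meridian of that colour therefore survives. So the side never changes, which is a contradiction.

Thus, some regular level $S=S^t$ has no meridians of one colour, white say. Any curve of $S\cap\Phi$ can be pushed into the white part of $S$. Hence, none of these curves bounds a compression disc for $S$.

It follows that a curve which is inessential in $\Phi$ is inessential in $S$. Otherwise, choose an exception that is innermost in $\Phi$. Removing trivial intersections from the disc that it bounds gives a compression disc for $S$. Conversely, a curve which is inessential in $S$ is inessential in $\Phi$, by incompressibility.

Remove all these curves by isotopies across balls. Every essential curve in the new white part of $S$ is isotopic into the old white part. So there are still no white meridians.

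Let $X$ be a white piece. We claim that $S\cap X$ is incompressible in $X$. If not, then since $T\cap X$ is incompressible, an innermost disc argument gives a compression disc with interior disjoint from $S\cup T$. Its boundary is essential in $S$, because all curves of $S\cap \Phi$ are. It is therefore a white meridian. This proves the claim.

Finally, suppose that a component of $S\cap X$ with non-empty boundary is boundary parallel in $X$. The product region is disjoint from $T$, by Lemma 3.1(iii). Push an innermost such component across its product region and into the adjacent black piece. This removes some curves of $S\cap\Phi$, and leaves the other white components unchanged. Repeat until there are none left. $\square$

We position every $S_j$ in this way. Call a piece $X$ *heavy* if some component $R$ of $T\cap X$, or of some $S_j\cap X$, has $-\chi(R)\ge D-2$.

**Lemma 3.3.** *Let $C$ be any $V_j$ or $W_j$. Then every component of $F'\cap C$ intersects $\partial_+C$. Moreover, each component of $F'$ lies in the boundary of a heavy piece.*

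*Proof.* A component of $F'\cap C$ is incompressible. If it missed $\partial_+C$, then it would be parallel into $\partial_-C$, contrary to Lemma 3.1(ii).

In particular, each component of $F'$ intersects some $S_j$. By Lemma 3.2, one of the two adjacent pieces contains an essential component of intersection with $S_j$. This piece is heavy, by Theorem 2.1(i). $\square$

## 4. Dividing the genus among the pieces

Let $C$ be any $V_j$ or $W_j$, and let $X$ be a piece. Let $C_X$ be the closure of $C\cap\operatorname{int}(X)$. Its boundary is the union of three surfaces, which meet along circles:
$$\partial_-C_X=C_X\cap\partial_-C,\qquad \partial_+C_X=C_X\cap\partial_+C,\qquad \partial_0C_X=C_X\cap F'.$$
No component of these surfaces is a disc or sphere. Define
$$\delta_X(C)=\chi(\partial_-C_X)-\chi(\partial_+C_X),\qquad c(X)=\sum_C\delta_X(C).$$
Since $\sum_X\delta_X(C)=\delta(C)$, equation (1) gives
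$$\sum_Xc(X)=4\,(g(M_\Gamma)-1).\tag{3}$$

**Lemma 4.1.** *The number $\epsilon_X(C)=\delta_X(C)-\chi(\partial_0C_X)$ is non-negative.*

*Proof.* Since $\chi(\partial C_X)=2\chi(C_X)$, we have
$$\epsilon_X(C)=2\big(\chi(\partial_-C_X)-\chi(C_X)\big).$$
Let $C'$ be the closure of $C-C_X$. By Lemma 3.3, each component of $C'$ and of $C_X$ intersects $\partial_+C$. Hence, $H_3(C_X,\partial_-C_X)=0$ and, by excision, $H_3(C,C_X\cup\partial_-C)=0$. Also, $H_2(C,\partial_-C)=0$, because $C$ is a compression body. The exact sequence of the triple $(C,\,C_X\cup\partial_-C,\,\partial_-C)$ now gives $H_2(C_X,\partial_-C_X)=0$.

Let $Y$ be a component of $C_X$, and let $\partial_-Y=Y\cap\partial_-C$. If $\partial_-Y$ is non-empty, then $\chi(Y)-\chi(\partial_-Y)=-b_1(Y,\partial_-Y)\le0$. If it is empty, then $\chi(Y)=\chi(\partial Y)/2\le0$, because $\partial Y$ is divided along circles into surfaces of non-positive Euler characteristic. Summing over $Y$ proves the lemma. $\square$

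Set $K=D-2-8k$.

**Lemma 4.2.** *Every piece satisfies $c(X)\ge-4k$. Every heavy piece satisfies $c(X)\ge K$.*

*Proof.* Write $\epsilon=\sum_C\epsilon_X(C)$. The surfaces $\partial_0C_X$ fill out $\partial X\cap F'$, and $\chi(\partial X)\ge-4k$. So
$$c(X)=\epsilon+\chi(\partial X\cap F')\ge\epsilon-4k.$$
This gives the first claim. For the second, it suffices to show that $\epsilon\ge D-2-4k$ when $X$ is heavy.

Let $R$ be a surface that makes $X$ heavy. Choose an initial segment of the sequence $V_1,W_1,V_2,W_2,\dots$ whose union $U$ has $R$ in its boundary. Let $R_U$ be the closure of $\partial U\cap\operatorname{int}(X)$. All its components have non-positive Euler characteristic, and so $-\chi(R_U)\ge D-2$. Consider
$$\sigma=\sum_{V_j\subset U}\delta_X(V_j)-\sum_{W_j\subset U}\delta_X(W_j).$$
The contributions of surfaces in the interior of $U$ cancel, apart from those of the thin components of $\partial X$. Each of the latter contributes $0$ or $\pm$ its Euler characteristic. Hence,
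$$\sigma\ge-\chi(R_U)+\chi(\partial X-F').$$
On the other hand, $\delta_X(V_j)\le\epsilon_X(V_j)$, and Lemma 4.1 gives $-\delta_X(W_j)\le-\chi(\partial_0(W_j)_X)$. Therefore,
$$\sigma\le\epsilon-\chi(\partial X\cap F').$$
Combining these, we obtain $\epsilon\ge-\chi(R_U)+\chi(\partial X)\ge D-2-4k$. $\square$

*Proof of Theorem 1.4.* Call a piece $X$ *large* if $c(X)\ge K$. Call it *bad* if it is large or adjacent to a large piece, and *good* otherwise. Suppose that there are $\ell$ large pieces and $b$ bad ones. Each piece has at most $2k$ neighbours, and so $b\le(2k+1)\ell$.

Let $X$ be good. By Lemmas 3.3 and 4.2, every component of $\partial X$ is thin. So $X$ is a union of blocks. Call a component of $\partial X$ an *entrance* or an *exit*, according to whether the adjacent compression body in $X$ is a $V_j$ or a $W_j$. A surface between two good pieces is an entrance for one and an exit for the other.

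The blocks in $X$ amalgamate to give a Heegaard surface $S_X$ for $X$, which separates the entrances from the exits. By (1),
$$c(X)=\chi(\partial X)-2\chi(S_X).$$
If $2g(S_X)\ge D$, then $c(X)\ge2D-4-4k\ge K$, and $X$ would be large. So Theorem 2.1(ii) applies to $S_X$.

We may therefore label the two sides of $\Sigma$ in $X$ as 'in' and 'out', with the following property. Let $w(X)$ be the number of entrances on the 'out' side plus the number of exits on the 'in' side. Then the passage from $\Sigma$ to $S_X$ involves at least $w(X)$ boundary stabilisations. Each increases the genus by two, and so
$$c(X)\ge c_0(X)+8w(X).\tag{4}$$

We now assign signs to the vertices of $\Gamma$. A good black piece is positive if its boundary lies on the 'out' side, and negative otherwise. The bad black pieces receive arbitrary signs. At least $f(\Gamma)$ edges have endpoints of the same sign. For all but at most $2kb$ of these, the white piece and the adjacent black pieces are good.

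Consider one of these edges, and the two boundary components of its white piece. They receive equal labels from the black pieces, and different labels from the white piece. So one of them receives the same label from both sides. Since it is an entrance on one side and an exit on the other, it is counted by $w$ for one of the two pieces. Different edges give different surfaces. Hence,
$$\sum_{X\ \mathrm{good}}w(X)\ge f(\Gamma)-2kb.$$

Combine this with (3), (4), Lemma 4.2 and the bound $c_0(X)\le16k$. We obtain
$$
\begin{aligned}
4\,(g(M_\Gamma)-1)&\ge\sum_{X\ \mathrm{good}}\big(c_0(X)+8w(X)\big)+K\ell-4kb\\
&\ge\sum_Xc_0(X)+8f(\Gamma)+K\ell-36kb.
\end{aligned}
$$
Now $K=120k^2-8k-2\ge36k(2k+1)$, and so $K\ell\ge36kb$. Together with Proposition 2.2, this proves (2). $\square$

## 5. Spin systems and periodic graphs

A *local energy* consists of a finite alphabet $A$, a finite set $\Omega\subset\mathbb Z^2$ and a function $E\colon A^\Omega\to\mathbb Z$. Given $x\colon\mathbb Z^2\to A$ and $z\in\mathbb Z^2$, write $E(x,z)$ for the value of $E$ on the pattern $\omega\mapsto x(z+\omega)$. For a finite index subgroup $\Lambda\le\mathbb Z^2$, set
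$$e_\Lambda=\min_x\sum_{z\in\mathbb Z^2/\Lambda}E(x,z),$$
where $x$ ranges over all $\Lambda$-periodic configurations. We abbreviate $e_{n\mathbb Z^2}$ to $e_n$.

Restrict an optimal $m\mathbb Z^2$-periodic configuration to an $n\times n$ square, and then repeat this square periodically. For fixed $m$, this shows that $e_n\le n^2e_m/m^2+O(n)$. Hence, $e_n/n^2$ converges to its infimum. This limit $e(E)$ is the *ground state energy per site*.

Given $\phi\colon\pi_1(M)\to\mathbb Z^2$, let $M_\Lambda$ denote the cover corresponding to $\phi^{-1}(\Lambda)$.

**Theorem 5.1.** *There is a closed orientable hyperbolic 3-manifold $M_B$, and an algorithm with the following property. Given a local energy $E$, it constructs a finite cover $M$ of $M_B$, a surjection $\phi\colon\pi_1(M)\to\mathbb Z^2$ and an integer $a$, such that*
$$g(M_\Lambda)-1=a\,[\mathbb Z^2:\Lambda]+8e_\Lambda$$
*for every finite index subgroup $\Lambda$. In particular, the Heegaard gradient of $(M,\phi)$ is $2a+16e(E)$.*

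*Proof.* We build a graph $G$ on which $\mathbb Z^2$ acts freely, with finite quotient. Initially it has two types of edge. Given signs on the vertices, an *ordinary* edge is violated if its endpoints have the same sign, and an *equality* edge is violated if they have different signs. Let $v_\Lambda$ be the least number of violated edges in $G/\Lambda$. Below, a *constant* is a fixed multiple of $[\mathbb Z^2:\Lambda]$.

**Step 1.** Expressing the energy by edges.

Choose $m\ge1$ and a surjection $p\colon\{\pm1\}^m\to A$. At each site, place vertices with signs $r_0,\dots,r_m$, and let them encode the letter $p(r_0r_1,\dots,r_0r_m)$. Then $E$ becomes a function of $L=(m+1)|\Omega|$ signs $s=(s_1,\dots,s_L)$, which is invariant under $s\mapsto-s$.

For each $u\in\{\pm1\}^L$ with $u_1=1$, introduce a further vertex at each site, with sign $t_u$. As in [5], consider
$$q_u=\frac{1+t_us_1}{2}\left(L-2-\sum_{i=2}^L\frac{1+u_is_1s_i}{2}\right).$$
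The minimum of $q_u$ over $t_u$ is $-1$ if $s=\pm u$, and is $0$ otherwise. Hence,
$$E(s)=\max E+\sum_u\big(\max E-E(u)\big)\min_{t_u}q_u,$$
where the coefficients in the sum are non-negative integers.

Since $s_1^2=1$, the expression $4q_u$ is an integer linear combination of $1$ and of products of two signs. Represent each term $+ss'$ by an ordinary edge and each term $-ss'$ by an equality edge, with multiplicity. Such a term is $1$ if its edge is violated and $-1$ if not. Doing this at every site, we obtain a graph for which $v_\Lambda$ is $2e_\Lambda$ plus a constant. This holds even when some of the $L$ vertices are identified in $G/\Lambda$.

**Step 2.** Making the graph connected.

If two vertices are joined by one edge of each type, then exactly one of these edges is violated. Add finitely many orbits of such pairs so that $G$ becomes connected. This changes $v_\Lambda$ by a constant.

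**Step 3.** Bounding the valence.

We use the method of [13]. There is a universal constant $\Delta$ such that, for every $r$, some graph with $r$ vertices and valence at most $\Delta$ has the following expansion property: at least $|U|$ edges leave any set $U$ of at most $r/2$ vertices. Such a graph can be found by exhaustive search.

Equivariantly replace each vertex of valence $r$ by one of these graphs, made of equality edges. Attach one of the original $r$ edge ends to each of its vertices. If the signs on this graph are not all equal, reverse those in the minority set $U$. This repairs at least $|U|$ edges and spoils at most $|U|$. Hence, $v_\Lambda$ is unchanged.

**Step 4.** Obtaining a cover of a bouquet.

Replace each equality edge by a path of two ordinary edges. This does not change $v_\Lambda$, which is now the frustration of $G/\Lambda$. Next, double every edge. This doubles the frustration and makes each valence even. Finally, add loops so that each valence is $2k$, where $k=\Delta+1$. This adds a constant. Thus, $f(G/\Lambda)$ is $4e_\Lambda$ plus a constant.

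The graph $\Gamma=G/\mathbb Z^2$ is finite, connected and $2k$-regular. By Petersen's 2-factor theorem, it covers the bouquet $B$ of $k$ circles. Note that $k$ is independent of $E$. Let $M=M_\Gamma$, and let $\phi$ be the composition $\pi_1(M)\to\pi_1(\Gamma)\to\mathbb Z^2$. This is surjective because $G$ is connected.

Then $M_\Lambda=M_{G/\Lambda}$, and Theorem 1.4 gives the required formula. Taking $\Lambda=\mathbb Z^2$ shows that $a$ is an integer. A triangulation of $M$ and a cocycle representing $\phi$ can be constructed from $G$ and one fixed triangulation of $M_B$. $\square$

## 6. Undecidability and transcendence

Consider Turing machines with a one-way infinite tape, whose squares are numbered $0,1,2,\dots$. The machine starts at square $0$ of a blank tape, in a non-halting state. We require that it never leaves the tape, and that it can halt only at square $0$. It is undecidable whether such a machine halts.

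**Proposition 6.1.** *There is an algorithm that converts such a machine into a local energy with the following properties:*

*(i) $e_1=0$;*

*(ii) if the machine does not halt, then $e_\Lambda=0$ for every $\Lambda$;*

*(iii) if it halts at time $\tau$, then $e_\Lambda<0$ whenever $\Lambda\cap[-\tau,\tau]^2=\{0\}$.*

*Proof.* At time $t$, the head lies in one of the squares $0,\dots,t$. The *record* of square $i\le t$ consists of its tape symbol, the state of the machine if the head is there, and two bits. These bits say whether it is a *left end* ($i=0$) and whether it is a *right end* ($i=t$). The $t+1$ records at time $t$ form *row $t$*.

Row $t+1$ is obtained from row $t$ by a local rule. The record of square $i$, together with those of its neighbours in the row, determines the next record of square $i$. At the right end, it also determines that of square $i+1$. Extend this rule arbitrarily to inputs that cannot occur in a running computation.

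The alphabet consists of a blank letter, and of all pairs comprising a record and a flag. The flag is either *open* or *closed*. A *seed* is a letter whose record is the unique one in row $0$. For a configuration $x$, call a site $z$ *faulty* if $x(z)$ is not blank and one of the following conditions fails.

(a) If $x(z)$ is not a right end, then $x(z+(1,0))$ is non-blank and has the same flag.

(b) If $x(z)$ is a closed left end, then its record shows a halting state.

(c) If $x(z)$ is open, then $x(z+(0,1))$ has the record prescribed by the local rule. So does $x(z+(1,1))$, when $x(z)$ is a right end. Here, the left neighbour of a left end and the right neighbour of a right end are ignored.

Define $E(x,z)$ to be $1$ if $z$ is faulty and $0$ otherwise, and then subtract $1$ if $x(z)$ is a seed. The blank configuration shows that $e_\Lambda\le0$. In a constant configuration, any seed is faulty, by (b) or (c). This proves (i).

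Suppose that the machine halts at time $\tau$. Place rows $0,\dots,\tau$ at the sites $(i,t)$ with $0\le i\le t\le\tau$. Make the last row closed and the others open. Repeat this triangle $\Lambda$-periodically, and leave all other sites blank. Under the hypothesis of (iii), the triangles are disjoint. There is then one orbit of seeds, and there are no faulty sites. This proves (iii).

Now suppose that the machine does not halt. Let $x$ be $\Lambda$-periodic, with a seed at $z$. Say that *level $t$* is *correct* if the records at the sites $z+(i,t)$, for $0\le i\le t$, form row $t$. Level $0$ is correct. If level $t$ is correct and contains no faulty site, then its flags agree by (a), and are open by (b). So level $t+1$ is correct, by (c).

The levels cannot all be correct, because periodicity puts another seed directly above $z$. Hence, there is a first level containing a faulty site. This level and all earlier ones are correct. Let $z'$ be its leftmost faulty site.

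We can recover $z$ from $z'$, by moving left to the first left end and then down to the first seed. So $z\mapsto z'$ is a $\Lambda$-equivariant injection from seeds to faulty sites. The total energy over $\mathbb Z^2/\Lambda$ is therefore non-negative. This proves (ii). $\square$

*Proof of Theorem 1.1 and Corollary 1.2.* Given a machine, apply Proposition 6.1 and then Theorem 5.1. This constructs $(M,\phi)$, where $M$ is a finite cover of $M_B$. Since $e_1=0$, we have $a=g(M)-1$, and so
$$g(M_n)-1=n^2(g(M)-1)+8e_n.$$
If the machine does not halt, then $e_n=0$ for all $n$, and the Heegaard gradient is $2a$. If it halts, then $e_n<0$ for all large $n$, and the Heegaard gradient is less than $2a$. This proves Theorem 1.1 and the first part of Corollary 1.2.

A computable bound on the first $n$ at which minimality fails would reduce the problem in Theorem 1.1 to finitely many applications of Li's algorithm [11]. So there is no such bound. $\square$

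The same proof shows that one cannot decide whether minimality persists in all the covers $M_\Lambda$, or in all those that are cyclic. This is because there are subgroups $\Lambda$ with cyclic quotient and with no short non-zero vectors.

For Theorem 1.3, we use the following result of Watson and Cubitt [20]. Here, NEEXP denotes non-deterministic doubly exponential time.

**Theorem 6.2.** *There is a fixed nearest-neighbour local energy $E$ for which the following problem is NEEXP-hard under exponential time Turing reductions. Given rationals $\alpha<\beta$ in binary, with the promise that $e(E)\notin[\alpha,\beta]$, decide whether $e(E)<\alpha$.*

Their energy is a sum of penalties for mismatched tiles and for rejecting computations, and these penalties may be taken to be integers. They define the energy per site using rectangles with free boundary. This gives the same limit $e(E)$, since the boundary of an $n\times n$ square affects the energy by $O(n)$.

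*Proof of Theorem 1.3.* Let $E$ be as in Theorem 6.2. A fixed real algebraic number can be compared with a given rational in polynomial time. So if $e(E)$ were algebraic, every problem in NEEXP could be solved in deterministic exponential time. This contradicts the time hierarchy theorem. Hence, $e(E)$ is transcendental.

Theorem 5.1 now provides a closed orientable hyperbolic 3-manifold $M$, and a surjection $\phi\colon\pi_1(M)\to\mathbb Z^2$, whose Heegaard gradient is the transcendental number $2a+16e(E)$. $\square$
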